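# The genera of the components of random nodal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors in the genus, which surfaces occur as components of a random real algebraic surface of large degree $d$ in $\mathbb RP^3$. For the Kostlan measure, with probability tending to one, there is a single giant component, every other component has genus $O((\log d)^{3/2})$, and every genus up to a constant times $(\log d)^{3/2}$ occurs. This follows from a local result: the compact nodal surfaces of genus $g$ of the Bargmann–Fock field have density $\exp(-\Theta(g^{2/3}))$. A main step is the local uniqueness of the large nodal domains of this field.

## Introduction

Let $d$ be a positive integer and let
$$P_d=\sum_{|\alpha|=d}a_\alpha\binom d\alpha^{1/2}X^\alpha$$
be the Kostlan polynomial in four variables, where the $a_\alpha$ are independent standard Gaussian variables. Its vanishing locus $Z_d\subset\mathbb RP^3$ is almost surely a smooth surface.

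Gayet and Welschinger proved that every fixed closed hypersurface of Euclidean space occurs with positive density in such random vanishing loci [GW14], and in the nodal sets of random sums of eigenfunctions of elliptic operators [GW16]. Their lower bound depends on the hypersurface through the choice of a barrier function, and comes with no matching upper bound. It does not tell which surfaces are present in a given degree. We answer this question for $Z_d$.

**Theorem 0.1.** *There exist $c,C>0$ such that the following holds with probability tending to one as $d\to\infty$.*

1. *Exactly one component of $Z_d$ has diameter larger than $(\log d)^2/\sqrt d$. Its Euler characteristic is at most $-c\,d^{3/2}$.*
2. *Every other component is an orientable surface of genus at most $C(\log d)^{3/2}$.*
3. *For every integer $0\le g\le c(\log d)^{3/2}$, some component is an orientable surface of genus $g$.*

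At the scale $1/\sqrt d$, the polynomial $P_d$ is modelled by the Bargmann–Fock field
$$f(x)=e^{-|x|^2/2}\sum_{\alpha\in\mathbb N^3}a_\alpha\frac{x^\alpha}{\sqrt{\alpha!}},\qquad x\in\mathbb R^3 .$$
This is the centered Gaussian field with covariance $e^{-|x-y|^2/2}$. Theorem 0.1 rests on the following local estimates.

**Theorem 0.2.** *There exist $c,C>0$ such that for every integer $g\ge1$:*

1. *the probability that a compact component of $f^{-1}(0)$ of genus at least $g$ meets the unit ball is at most $C\exp(-cg^{2/3})$;*
2. *the probability that the ball $B(0,Cg^{1/3})$ contains a compact component of $f^{-1}(0)$ of genus exactly $g$ is at least $\exp(-Cg^{2/3})$.*

Let $\nu_g$ be the expected number of compact components of genus $g$ per unit volume, each being counted at its point of least first coordinate. The positivity of $\nu_g$ is the Bargmann–Fock form of the theorem of Gayet and Welschinger.

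**Corollary 0.3.** *For every $g\ge1$,*
$$\exp(-Cg^{2/3})\le\nu_g\le C\exp(-cg^{2/3}).$$

The exponent has a simple meaning. A typical region of volume $g$ carries about $g$ handles, and cutting it off from the rest of the nodal set costs its surface area. Showing that nothing cheaper can happen requires the next result.

**Theorem 0.4.** *For $\ell$ large, the following holds for both signs with probability at least $1-e^{-c\ell}$. The set $\{\pm f\ge0\}\cap B(0,\ell/2)$ contains a path of diameter at least $\ell/4$. Any two paths of diameter at least $\ell/10$ in $\{\pm f\ge0\}\cap B(0,\ell)$ are joined in $\{\pm f\ge0\}\cap B(0,2\ell)$.*

The constants $c$ and $C$ are not matched. We also do not treat the sharp spectral cut-offs of [GW16] or monochromatic waves, since the Gaussian decay of the covariance is used in an essential way.

Several earlier works are close to these results. Following Nazarov and Sodin [NS], Sarnak and Wigman [SW] constructed the limit law of the topological type of a nodal component of a band-limited function. They showed that it has full support and that its Betti numbers have finite mean, and they asked about its profile in dimension three. Corollary 0.3 gives the tail of the corresponding law for the Kostlan ensemble. Duminil-Copin, Rivera, Rodriguez and Vanneuville [DRRV] proved that $f^{-1}(0)$ has an unbounded component. Severo proved the sharpness of the phase transition [Se1] and the uniqueness of the unbounded component [Se2]. Local uniqueness is left open in [DRRV] and [Se1], and Theorem 0.4 establishes it at level zero. Giant excursion components on the two-sphere are studied in [MW].

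The exponent $2/3$ is the one found by Kesten and Zhang [KZ] for the volume of finite clusters in Bernoulli percolation, and our coarse graining follows [Pi]. Cameron–Martin shifts replace finite energy, as in [Se1, Se2]. Approximation by polynomials of low degree comes from [DL, An], and its combination with Rouché's theorem from [BPPSS]. The only percolation theorem that we use without proof is a planar estimate of Muirhead and Vanneuville [MV], recalled in §2.1.

The first section localizes the field and bounds the number of handles that a region can hold. The second proves Theorem 0.4. The third proves Theorem 0.2 and Corollary 0.3, and the last one deduces Theorem 0.1.

## 1. The local model and its localization

We first collect standard facts. We then set up a scheme which replaces events depending on the analytic field $f$ by events of finite range. In the third paragraph we apply it to the critical points of a coordinate function on the nodal set.

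### 1.1 The local model

The constants $c,C>0$ may change from line to line. If $Q$ is a cube, $aQ$ is the concentric cube dilated by $a$. The $C^2$-norm bounds the value, the gradient and the operator norm of the Hessian.

Write $f=q*W$, where $W$ is white noise and $q(x)=(2/\pi)^{3/4}e^{-|x|^2}$. Then $f=\sum_{w\in\mathbb Z^3}f_w$, where the fields $f_w=q*(\mathbf 1_{w+[0,1)^3}W)$ are independent and entire. Set
$$Y_w=\sup_{x\in\mathbb C^3}|f_w(x)|\exp\big(\tfrac12|\mathrm{Re}\,x-w|^2-2|\mathrm{Im}\,x|^2\big).$$
This supremum has finite mean, as one sees by summing over unit cubes of $\mathbb C^3$. By Fernique's theorem, $\mathbb P(Y_w>t)\le Ce^{-ct^2}$. We put $f^{z,r}=\sum_{|w-z|\le r}f_w$.

The Cameron–Martin space $\mathcal H$ of $f$ contains the functions $p(x)e^{-|x-z|^2/2}$ for all real polynomials $p$. In particular it contains $\kappa_z=e^{-|\cdot-z|^2/2}$, and $\langle f,\kappa_z\rangle=f(z)$. For $h\in\mathcal H$,
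$$\mathbb P(f-h\in S)=\mathbb E\big[\mathbf 1_S(f)e^{-\langle f,h\rangle-\|h\|^2/2}\big],\qquad \mathbb P(f+h\in S)\le e^{\|h\|^2/2}\,\mathbb P(f\in S)^{1/2}.\tag{1.1}$$

We have $\mathbb P(\|f\|_{C^2(B(0,r))}>t)\le Cr^3e^{-ct^2}$ for $r\ge1$. Let $u$ be deterministic with $\|u\|_{C^2(B(0,r+1))}\le B$, where $B\ge r\ge2$. A net of mesh $\epsilon\le1$ and the bounded density of $(f(x),\nabla f(x))$ give
$$\mathbb P\Big(\min_{B(0,r)}\big(|f+u|+|\nabla(f+u)|\big)\le\epsilon\Big)\le CB^7\epsilon+Ce^{-cB^2}.\tag{1.2}$$
Almost surely, zero is a regular value of $f$ and $x_1$ is a Morse function on $f^{-1}(0)$.

We use two topological facts.

* **(T1)** In $\mathbb R^3$, in $S^3$ or in a cube, every component of a regular nodal set separates. Hence two nodal domains share at most one such component.
* **(T2)** Suppose that a closed connected surface of $S^3$ separates loops $\gamma_+^1,\dots,\gamma_+^N$ from loops $\gamma_-^1,\dots,\gamma_-^N$, with invertible linking matrix. Then its genus is at least $N$, because the genus equals the first Betti number of each side.

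Two cubes of a grid are *$*$-adjacent* if they touch, and *adjacent* if they share a face. Let $S$ be a set of cubes. A cube is *exposed* if, for each $*$-cluster of $S$, it belongs to the unbounded component of the complement of this cluster. The connectedness of boundaries in $\mathbb Z^3$ [Ti] gives the following, where distances are counted in cubes.

* **(L1)** If the clusters of $S$ have diameter at most $D$, two exposed cubes are joined by a path of adjacent cubes outside $S$. This path can be chosen within distance $D+1$ of the smallest box containing both.
* **(L2)** Under the same assumption, a $*$-path of diameter $N$ contains at least $N/(D+3)-1$ exposed cubes.
* **(L3)** If $A$ is finite and connected, the cubes of $A$ adjacent to the unbounded component of its complement form a $*$-connected set. By the Loomis–Whitney inequality, this set has at least $|A|^{2/3}$ elements.

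When working in a box, we apply (L1) and (L2) to the union of the clusters meeting this box.

### 1.2 Defects

Fix an integer $L$. The *dyadic cubes* are the cubes $z+[0,r)^3$ with $r=2^jL$, $j\ge0$ and $z\in r\mathbb Z^3$. Those of side $L$ are the *cells*.

A *system of defects* of range $K$ assigns to each dyadic cube $Q$ of side $r$ an event which depends only on the $f_w$ with $\mathrm{dist}(w,Q)\le Kr$. We then call $Q$ *defective* when this event occurs, and denote by $p_r$ an upper bound for its probability. A cell is *tainted* if it lies in a defective cube. For a set $A$ of cells, $N_r(A)$ is the number of defective cubes of side $r$ which meet $A$.

The next lemma is the usual estimate for greedy lattice animals, compare [CGGK].

**Lemma 1.1.** *Let $n\ge1$. The probability that $N_r(A)\ge n$ for some $*$-connected set $A$ of at most $V$ cells containing a given cell is at most $\big(C(1+V/n)^3p_r\big)^{n/C}$, where $C=C(K)$.*

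**Proof.** Split the cubes of side $r$ into $C$ periodic classes, in each of which the defects are independent. One class contains $n'=\lceil n/C\rceil$ defective cubes meeting $A$. Visit them along a tour of a spanning tree of $A$, starting from the given cell. The successive displacements, in units of $r$, form an element of $(\mathbb Z^3)^{n'}$ of $\ell^1$-norm at most $6V$. There are at most $(C(1+V/n'))^{3n'}$ such elements, and each has probability at most $p_r^{n'}$. $\square$

**Corollary 1.2.** *Let $b\in\{2,32\}$ and $\epsilon>0$. Assume that $p_{2^jL}\le\epsilon_0\exp(-b^j)$ for all $j$, with $\epsilon_0=\epsilon_0(\epsilon,K)$ small enough. Then the probability that a given cell belongs to a $*$-connected set of $V$ tainted cells is at most $\epsilon e^{-cV^{1/4}}$ if $b=2$, and at most $\epsilon e^{-cV}$ if $b=32$. Here $c=c(K)$.*

**Proof.** For such a set $A$ we have $\sum_j8^jN_{2^jL}(A)\ge V$. Hence $N_{2^jL}(A)\ge n_j=\lceil 16^{-j}V/2\rceil$ for some $j$. By Lemma 1.1, this has probability at most $(C\epsilon_0)^{1/C}\exp(-cb^jn_j)$. Now $b^jn_j\ge b^j$. Moreover $b^jn_j\ge cV^{1/4}$ if $b=2$, and $b^jn_j\ge V/2$ if $b=32$. It remains to sum over $j$. $\square$

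Say that $z$ is *$r$-calm* if $Y_w\le\max(r,|w-z|)^3$ for all $w$. This fails with probability at most $Ce^{-cr^6}$. Given $K_0$, there exists $K\ge2$ such that for $r$ large, $r$-calmness implies
$$|f-f^{z,Kr}|\le\tfrac14e^{-K_0r^2}\quad\text{on the complex ball of radius }100r\text{ about }z.\tag{1.3}$$

**Lemma 1.3.** *Fix $K_0$ and let $L$ be large. For each dyadic cube $Q$ of side $r$ and center $z$, let $\mathcal B_Q$ be a set of entire functions. Assume that $f$ is within distance $e^{-K_0r^2}$ of $\mathcal B_Q$ with probability at most $p'_r$, for the uniform norm on the ball of (1.3).*

*Then there is a system of defects of range $K(K_0)$, with $p_r=p'_r+e^{-r^5}$, such that $f\notin\mathcal B_Q$ whenever no dyadic cube containing $Q$ is defective.*

**Proof.** Declare $Q$ defective in either of two cases: $Y_w>r^3$ for some $w$ with $\mathrm{dist}(w,Q)\le Kr$, or $f^{z,Kr}$ is at distance less than $\frac12e^{-K_0r^2}$ from $\mathcal B_Q$. The bound on $p_r$ follows from (1.3). If no dyadic cube containing $Q$ is defective, then $z$ is $r$-calm, and (1.3) gives $f\notin\mathcal B_Q$. $\square$

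By Cauchy's estimates, the distance in Lemma 1.3 also controls derivatives on the real ball of radius $99r$.

### 1.3 Expected and unexpected numbers of critical points

For a function $v$, we call *critical points of $v$* the real solutions of $v=\partial_2v=\partial_3v=0$. They are the critical points of $x_1$ on $v^{-1}(0)$. When $x_1$ is Morse, a compact component of genus $g$ contains at least $2g+2$ of them.

**Proposition 1.4.** *There exist $K_0,C$ such that for every large integer $r$, the following holds with probability at least $1-e^{-r^4}$. Every entire function $v$ with $|v-f|\le e^{-K_0r^2}$ on the complex ball of radius $100r$ about $0$ has at most $Cr^6$ critical points in $[-r,r]^3$.*

**Proof.** Let $F=e^{x\cdot x/2}f=\sum a_\alpha x^\alpha/\sqrt{\alpha!}$ and $G=(F,\partial_2F,\partial_3F):\mathbb C^3\to\mathbb C^3$. Define $G_v$ from $v$ in the same way, so that its real zeros are the critical points of $v$. Let $D_t$ be the set of points of $\mathbb C^3$ whose six real coordinates lie in $[-t,t]$. Put $m=\Lambda r^2$ and $\sigma=e^{-m}$, where $\Lambda$ is a large integer. Until $\Lambda$ is fixed, the constants do not depend on it, and $r$ is large in terms of $\Lambda$.

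Outside an event of probability $e^{-cm^3}$, we have $\sum_{|\alpha|=j}a_\alpha^2\le\max(j,m)^3$ for all $j$. Recall that $\sum_{|\alpha|=j}|x^\alpha|^2/\alpha!=|x|^{2j}/j!$. It follows that on $D_{2r+1}$,
$$|dG|\le e^{Cr^2}\quad\text{and}\quad|G-G_m|\le\sigma,$$
where $G_m$ is built from the Taylor polynomial of $F$ of degree $m$. For $K_0$ large we also have $|G-G_v|\le\sigma$ there.

Suppose that no path in $\{|G|<3\sigma\}\cap D_{2r}$ joins $D_r$ to $\partial D_{2r}$. Let $U$ be the union of the components of $\{|G|<3\sigma\}$ which meet $D_r$. It is bounded, and $|G|=3\sigma$ on $\partial U$. By Rouché's theorem, $G_v$ and $G_m$ have the same finite number of zeros in $U$, counted with multiplicity. By Bézout's theorem this number is at most $m^3$. All zeros of $G_v$ in $D_r$ lie in $U$. So it remains to bound the probability of such a path.

Along such a path, one of the real coordinates, up to sign, takes the $k=r^2$ values $r+i/r$, $1\le i\le k$. Say that it is the real or imaginary part of $x_j$. We get points $x^1,\dots,x^k$ on $k$ fixed real hyperplanes, with $|G(x^i)|<3\sigma$. Set $\theta=\sigma^{1/19}$, and move each $x^i$ inside its hyperplane as follows.

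* If $|\mathrm{Im}\,x^i|\ge\theta$, move it to a net of mesh $\sigma$ with $(Cr/\sigma)^5$ points. Then $|G(x^i)|\le e^{Cr^2}\sigma$ and $|\mathrm{Im}\,x^i|\ge\theta/2$.
* Otherwise, move it to a real net of mesh $\theta$ with $(Cr/\theta)^2$ points. Then $|G(x^i)|\le e^{Cr^2}\theta$.

For fixed net points, we bound the density of $(G(x^i))_i$. This vector takes values in a product of copies of $\mathbb C^3$ and $\mathbb R^3$. Put $w_l=x_j^l$ and
$$L_i(x)=\prod_{l\ne i}\big((x_j-w_l)(x_j-\bar w_l)\big)^2 .$$
This real polynomial vanishes to second order at $x^l$ for $l\neq i$. Both $|w_i-w_l|$ and $|w_i-\bar w_l|$ are at least $|i-l|/r$. Therefore $|L_i(x^i)|\ge(cr)^{4(k-1)}$ and $|\nabla L_i/L_i|(x^i)\le r^C$. Give polynomials the norm for which the $x^\alpha/\sqrt{\alpha!}$ are orthonormal. Then the product of $L_i$ with a monomial of degree at most three has norm at most $(Cr)^{4(k-1)}r^C$.

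At a real point, any real 1-jet is the jet of a real affine function. At a point $x$ with $|\mathrm{Im}\,x|\ge\theta/2$, any complex 1-jet of size one is the jet of a real cubic with coefficients at most $r^C\theta^{-3}$. Indeed, take a complex cubic having this jet at $x$ and vanishing to second order at $\bar x$, and add the polynomial with conjugate coefficients.

Thus each real coordinate of $G(x^i)$ can be set to one, and all other coordinates of $(G(x^l))_l$ to zero, by a real polynomial of controlled norm. This norm is at most $e^{Cr^2}$ in the real case and $e^{Cr^2}\theta^{-3}$ in the complex case. By Hadamard's inequality, the density of $(G(x^i))_i$ is at most the product of these norms.

In the union bound over the nets, each index $i$ therefore contributes a factor at most
$$e^{Cr^2}\big(\sigma^{-5}(\sigma\theta^{-3})^6+\theta^{-2}\theta^3\big)=2e^{Cr^2}\sigma^{1/19}.$$
This is at most $e^{-2r^2}$ when $\Lambda$ is large. Since $k=r^2$, the result follows. $\square$

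**Corollary 1.5.** *Fix $L$ large. There exist $c,C$ such that for all $V,t\ge1$, the following has probability at most $C\exp(-ct^{2/3})$: some $*$-connected set of at most $V$ cells, containing a given cell, contains more than $CV+t$ critical points of $f$.*

**Proof.** Apply Lemma 1.3, where $\mathcal B_Q$ is the set of functions with more than $Cr^6$ critical points in $Q$. We get $p_r\le2e^{-r^4}$. Almost surely, a tainted cell lies in a maximal defective cube. If this cube has side $r$, its parent contains at most $C(2r)^6$ critical points. So a set $A$ of at most $V$ cells contains at most $CV+C\sum_rr^6N_r(A)$ of them.

Let $M\ge1$ and let $n_r$ be the least integer larger than $(M+Vr^{-3})r^{-4}$. Then $V/n_r\le r^7$. By Lemma 1.1, the probability that $N_r(A)\ge n_r$ for some $A$ is at most $\exp(-cr^4n_r)\le\exp(-c\max(M,r^4))$.

Hence, outside an event of probability $Ce^{-cM}$, we have $r^4N_r(A)\le2\max(M,Vr^{-3})$ for all $r$ and $A$. Since $N_r(A)$ is an integer,
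$$\sum_rr^6N_r(A)\le\sum_{r^4\le2M}2Mr^2+\sum_r2V/r\le CM^{3/2}+CV .$$
Take $M=ct^{2/3}$. $\square$

## 2. Uniqueness of the large nodal domains

We first build a connected network in $\{f>0\}$, by bending planes in the direction in which $f$ increases. We then show that adding a large Gaussian bump to $f$ usually creates no connection other than those through its center. This allows us to attach every long path to the network without changing the level.

### 2.1 Crossings of corrugated planes

The restriction of $f$ to a plane is the planar Bargmann–Fock field $f_0$. We use the polynomial bound on its near-critical window [MV, Theorem 1.15]. It states that for some $c_1\in(0,1)$, the probability that $\{f_0\ge-R^{-c_1}\}$ crosses $[0,3R]\times[0,R]$ lengthwise tends to one as $R\to\infty$.

For a function $v$ on $\mathbb R^3$, for $\tau\in(0,1)$ and $y\in\mathbb R^2$, set
$$v^\tau(y)=v\big(y,\tau\chi(\partial_3v(y,0))\big),\qquad\chi(t)=\min(\max(t,0),1).$$
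A path in $\{v^\tau\ge\delta\}$ lifts to a path in $\{v\ge\delta\}$ within distance one of the plane.

The next lemma is an enhancement estimate in the spirit of [AG]. Its test function has the sign pattern used in [CE].

**Lemma 2.1.** *Let $\tau=R^{-c_1/2}$. For some $c>0$, the probability that $\{f^\tau\ge c\tau\}$ crosses $[0,3R]\times[0,R]$ lengthwise tends to one.*

**Proof.** The fields $f_0=f(\cdot,0)$ and $f_1=\partial_3f(\cdot,0)$ are independent planar Bargmann–Fock fields. By Taylor's formula, with probability tending to one,
$$f^\tau\ge f_0+\tau\mathbf 1_{f_1\ge1}-\tau^2\log R\quad\text{on the rectangle.}\tag{2.1}$$

Let $\tilde f_1$ be obtained by truncating the convolution kernel of $f_1$ at radius $\log R$. With probability tending to one, $|\tilde f_1-f_1|\le1$ on the rectangle. Let $\eta(a)$ be the indicator of the event that $\tilde f_1\ge2$ on the disc of center $a$ and radius $2$. Its mean $p$ is bounded below uniformly in large $R$. Put
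$$\varphi(y)=(1-|y|^2/4)e^{-|y|^2/2},\qquad\psi(y)=\frac1{4\pi}\int_{\mathbb R^2}\eta(a)\varphi(y-a)\,da .$$
The function $\varphi$ belongs to the Cameron–Martin space of $f_0$. It satisfies $\varphi\le\mathbf 1_{|y|\le2}$ and $\int\varphi=\pi$. Hence $\psi\le\mathbf 1_{\tilde f_1\ge2}$ and $\mathbb E\psi=\mu:=p/4$.

Consider the points of the rectangle on the grid of mesh $R^{-2}$. For a function $u$ on these points, let $\Phi(u)$ be the probability that $\{u+\zeta\ge0\}$ contains a lengthwise grid crossing. Here the $\zeta_y$ are independent, with a fixed smooth density rescaled to $[-R^{-2},R^{-2}]$. The function $\Phi$ is smooth and $0\le\partial_y\Phi\le CR^2$. Set
$$u_t=f_0+\tau\mu/4+t\tau(\psi-3\mu/4),\qquad0\le t\le1 .$$
By [MV], $\mathbb E\Phi(u_0)\to1$.

Fix $a$. Let $h$ be the contribution to $t\tau\psi$ of the disc of center $a$ and radius $3\log R$. Then $u_t-h$ is independent of $\eta(a)$, and $\|h\|\le C\tau\log^2R$.

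Condition on $\tilde f_1$ and apply the Cameron–Martin formula to $f_0$. Outside an event of probability $e^{-c\log^2R}$, the density is $1+O(\epsilon)$, where $\epsilon=\tau\log^3R$. Using this twice, and up to additive errors $O(R^{-100})$,
$$\mathbb E[\eta(a)\partial_y\Phi(u_t)]=(1+O(\epsilon))\,p\,\mathbb E[\partial_y\Phi(u_t-h)]=(1+O(\epsilon))\,p\,\mathbb E[\partial_y\Phi(u_t)].$$
Integration against $\varphi(y-a)/4\pi$ gives
$$\mathbb E[\psi(y)\partial_y\Phi(u_t)]=(\mu+O(\epsilon))\,\mathbb E[\partial_y\Phi(u_t)]+O(R^{-100}).$$
Summing over the $O(R^6)$ grid points, we get $\frac d{dt}\mathbb E\Phi(u_t)\ge-R^{-90}$. Thus $\mathbb E\Phi(u_1)\to1$, where $u_1=f_0+\tau\psi-\tau\mu/2$.

With probability tending to one, the gradients of $f_0$ and $\psi$ are at most $\log R$ on the rectangle. We then conclude from (2.1). $\square$

A *cross* about a square of side $L$ is a pair of lengthwise crossings of the $3L\times L$ and $L\times3L$ rectangles centered on this square. Crosses about equal or adjacent squares intersect.

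**Proposition 2.2.** *There exist $\tau,\delta>0$ such that for $R$ large, $\{f^\tau\ge\delta\}$ crosses $[0,3R]\times[0,R]$ lengthwise with probability at least $1-\exp(-R^{1/5})$.*

**Proof.** Take $L$ large, $\tau=L^{-c_1/2}$ and $\delta=c\tau/2$. For each cell with bottom face in $\{x_3=0\}$, let $\mathcal B_Q$ be the set of $v$ such that $\{v^\tau\ge\delta\}$ has no cross about this face. Let $\mathcal B_Q$ be empty for all other dyadic cubes. By Lemma 2.1, we may apply Lemma 1.3 and then Corollary 1.2.

By planar duality, the absence of a crossing at scale $R$ forces a $*$-path of $cR/L$ tainted cells. This has probability at most $CR\exp(-cR^{1/4})$. $\square$

By symmetry, the same estimate holds in every plane, and for $-f$. We fix $\tau$ and $\delta$ from now on.

### 2.2 Clean cells

Let $L$ be a new large integer. For the center $z$ of a cell, set
$$h_z=e^{50L^2}\kappa_z .$$
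We call $z$ *clean* for $f$ if $|f|\le\log L$ on $B(z,2L)$, and if every point $p$ with $-h_z(p)<f(p)<0$ satisfies one of the following.

* **(I)** On the segment $[p,z]$, we have $f+h_z\ge\min\big(1,(f+h_z)(p)\big)$.
* **(II)** The point $p^*=p+2|f(p)|\,\nabla f(p)/|\nabla f(p)|^2$ is defined, $f(p^*)\ge0$, and $|p^*-p|\le2\min\big(1,\sqrt{|f(p)|}\big)$.

By Taylor's formula, (II) holds as soon as, for some $A\ge1$,
$$\|f\|_{C^2(B(p,2))}\le A\quad\text{and}\quad|\nabla f(p)|^2\ge2A|f(p)|.\tag{2.2}$$

**Proposition 2.3.** *For $L$ large, there is a system of defects satisfying the assumption of Corollary 1.2 with $b=2$ and having the following properties.*

1. *The center $z$ of an untainted cell is clean.*
2. *Each untainted cell meets a path-connected set $\mathcal N_z\subset\{f\ge\delta/4\}\cap B(z,10L)$, and the sets of two adjacent untainted cells intersect.*

**Proof.** On a dyadic cube of side $r$, we impose the following condition on $v$.

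* **(a)** Within distance $50r$ of the center, $\|v\|_{C^2}\le r$ and $|v|+|\nabla v|\ge e^{-r^2}$.

On a cell of center $z$, we impose three more, with $h=h_z$.

* **(b)** $\|v\|_{C^2(B(z,50L))}\le\log L$.
* **(c)** No $p\in B(z,20L)$ satisfies $h(p)\le L^{-3/2}$, $|v(p)|\le h(p)$ and $|\nabla v(p)|^2\le2h(p)\log L$.
* **(d)** For each $t\in L^{-1}\mathbb Z$ with $|t-z_3|\le L$, the set $\{v(\cdot+te_3)^\tau\ge\delta/2\}$ has a cross about the projection of the cell.

Apply Lemma 1.3 with $K_0=1000$, where $\mathcal B_Q$ is the set of functions violating one of these conditions. By (1.2), condition (a) contributes $e^{-cr^2}$ to $p'_r$. Conditions (b) and (d) contribute $o(1)$ as $L\to\infty$, the latter by Proposition 2.2.

For (c), note that $h\ge e^{-150L^2}$ on $B(z,20L)$, so the allowed perturbation only changes constants. Consider the shell $\{\eta/e<h\le\eta\}\cap B(z,20L)$, where $\eta=e^{-j}L^{-3/2}$ and $j\ge0$. It has thickness $O(1/L)$. So it is covered by $CL^2(L^{-1}+\sqrt\eta)\eta^{-3/2}$ balls of radius $\sqrt\eta$.

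Suppose that (b) holds and (c) fails in this shell. At the center of one of the balls, $|f|\le C\eta\log L$ and $|\nabla f|\le C\sqrt\eta\log L$. This has probability at most $C(L\eta+L^2\eta^{3/2})\log^4L$. The sum over $j$ is $O(L^{-1/4}\log^4L)$. Hence Corollary 1.2 applies.

Now let the cell of center $z$ be untainted. Let $-h(p)<f(p)<0$ and $u=|p-z|$. We distinguish four cases.

* If $u\ge20L$, then $h(p)\le e^{-3u^2/8}$. Condition (a) for the dyadic cube containing $z$ with $20r\le u<40r$ gives (2.2) with $A=r$.
* If $u<20L$ and $h(p)\le L^{-3/2}$, then (b) and (c) give (2.2) with $A=\log L$.
* If $u\le10L-1$, then $h\ge e^{9L}$ on $[p,z]$, and (I) holds.
* In the remaining case, $u>10L-1$ and $h(p)>L^{-3/2}$. If $|\nabla f(p)|\ge uh(p)/2$, then (2.2) holds with $A=\log L$. Otherwise $f+h$ has positive derivative at $p$ in the direction of $z$. It is convex along $[p,z]$ until the distance to $z$ reaches $10L-1$, because the second derivative of $h$ there is at least $80L^{1/2}$. So (I) holds.

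This proves the first assertion.

For the second, lift all the crosses given by (d). Two crosses at consecutive heights intersect in projection. By (b), the two lifts of an intersection point are at distance $O(\log L/L)$, so that $f\ge\delta/4$ on the segment between them. Let $\mathcal N_z$ be the union of the lifts and of these segments. Adjacent cells share a height $t$, at which their crosses intersect. $\square$

We fix such an $L$.

### 2.3 Proof of Theorem 0.4

Let $Q$ be a cube of side $R$. We say that a function $v$ has *property $U(Q)$* if the two following conditions hold.

* For each sign, any two paths of diameter at least $R/10$ in $\{\pm v\ge0\}\cap3Q$ are joined in $\{\pm v\ge0\}\cap9Q$.
* Each of the $27$ cubes of side $R$ composing $3Q$ contains in its interior loops $\gamma_\pm\subset\{\pm v>0\}$ of diameter at least $R/10$, with linking number one.

**Proposition 2.4.** *With probability tending to one as $R\to\infty$, every $v$ with $\|v-f\|_{C^1(10Q)}\le R^{-10}$ has property $U(Q)$.*

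**Proof.** In each of the $27$ cubes, choose two planar annuli of size and width comparable to $R$, whose unit neighbourhoods form a Hopf link. Proposition 2.2 provides a circuit with $f\ge\delta$ along the first and one with $f\le-\delta$ along the second. This gives the second condition.

We prove the first condition for the positive sign. Put $\eta=R^{-10}$, $k=200$ and $n=\lceil R^{1/2}\rceil$. Split the centers of the cells in $4Q$ into residue classes modulo $L\lfloor R^{1/10}\rfloor$ in each coordinate.

*Step 1: an event of small probability.* Fix points $x,y$ and a class $\mathcal Z$. A point $z\in\mathcal Z$ is a *contact* for $f$ if:

* $z$ is clean;
* $x$ is joined to $B(z,2L)$ in $\{f\ge\eta\}\cap4Q$;
* for every set $Z\subset\mathcal Z\setminus\{z\}$ with $|Z|\le k$, the point $y$ is joined to $B(z,2L)$ in $\{f\ge\eta\}\cap7Q$ by a path avoiding the balls $B(z',\log R)$, $z'\in Z$.

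Let $B$ be the set of functions $f$ with at least $n$ contacts, such that $x$ and $y$ are not joined in $\{f\ge0\}\cap8Q$. We claim that
$$\mathbb P(f\in B)\le Cn^{-k}.\tag{2.3}$$

For $Z\subset\mathcal Z$ with $|Z|=k$, let $h_Z=\sum_{z\in Z}h_z$. Let $B_Z$ be the set of $f\in B$ for which all points of $Z$ are contacts. Since $|f(z)|\le\log L$ at a contact, (1.1) gives $\mathbb P(f\in B_Z+h_Z)\ge c\,\mathbb P(f\in B_Z)$. Moreover $\sum_Z\mathbb P(f\in B_Z)\ge\binom nk\mathbb P(f\in B)$. So (2.3) follows once we show that the sets $B_Z+h_Z$ are pairwise disjoint.

Suppose that $f+h_Z=f'+h_{Z'}$ with $f\in B_Z$, $f'\in B_{Z'}$ and $Z\ne Z'$. After cancelling common terms, we may assume that $Z$ and $Z'$ are disjoint and nonempty. Outside $B(z,\log R)$ we have $h_z\le\eta/(8k)$.

Choose $z'\in Z'$ and a path $\gamma$ from $x$ to $B(z',2L)$ in $\{f'\ge\eta\}\cap4Q$. Outside the balls $B(z,\log R)$, $z\in Z$, we have $f\ge\eta/2$ on $\gamma$. Inside such a ball, $|f'-f-h_z|\le\eta/4$, so that $f+h_z\ge\eta/2$ on $\gamma$. Hence every point of $\gamma$ where $f<0$ satisfies (I) or (II), for the corresponding $z$.

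Suppose that one of them, $p$, satisfies (I). Then $f'>0$ on $[p,z]$ and on $B(z,2L)$. Since $z$ is a contact for $f$, some path in $\{f\ge\eta\}\cap7Q$ joins $B(z,2L)$ to $y$ and avoids the balls about $Z'$. Along it, $f'\ge f-h_{Z'}>0$. So $x$ and $y$ are joined in $\{f'\ge0\}\cap8Q$, a contradiction.

Otherwise, replace each point $p$ of $\gamma$ where $f(p)<0$ by $p^*$. By (II), this gives a continuous path in $\{f\ge0\}$ with the same endpoints. We have $f>0$ on $B(z',2L)$, since $f\ge f'+h_{z'}-\eta$ there. Since $z'$ is a contact for $f'$, this ball is joined to $y$ by a path in $\{f'\ge\eta\}\cap7Q$ avoiding the balls about $Z$. Along it, $f>0$. So $x$ and $y$ are joined in $\{f\ge0\}\cap8Q$, again a contradiction. This proves (2.3).

*Step 2: attaching the long paths.* By (1.2), Proposition 2.3 and (2.3), the following hold with probability tending to one.

* On $10Q$, $\|f\|_{C^2}\le R$ and $|f|+|\nabla f|\ge R^{-8}$.
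* The clusters of tainted cells meeting $9Q$ have diameter at most $\log^5R$.
* The event $B$ fails for all classes $\mathcal Z$ and all $x,y\in R^{-12}\mathbb Z^3\cap9Q$. There are fewer than $R^{80}$ such triples.

Choose an exposed cell in $6Q\setminus5Q$. Let $y$ be a grid point joined to the set $\mathcal N$ of this cell by a short segment in $\{f\ge\eta\}$.

Let $\gamma$ be a path of diameter at least $R/10$ in $\{v\ge0\}\cap3Q$. The gradient flow of $f$ deforms it into $\{f\ge2\eta\}$ and moves its points by $O(R^{-2})$. Along the way $v$ increases, since $\nabla v\cdot\nabla f>0$ where $|f|\le2\eta$. Join the new path to a grid point $x$ by a short segment in $\{f\ge\eta\}$.

By (L2), the new path meets at least $R^{9/10}$ exposed cells. At least $n$ of their centers lie in one class $\mathcal Z$. We check that each such center $z$ is a contact. Add to the tainted cells those whose center is within $10L+\log R$ of at most $k$ other points of $\mathcal Z$. The modified clusters have diameter $O(\log^5R)$ and are far from $z$ and $y$. So (L1) and Proposition 2.3 provide the required path.

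Since $B$ fails, $x$ is joined to $y$ in $\{f\ge0\}\cap8Q$. The gradient flow moves this connection into $\{f\ge\eta\}\subset\{v\ge0\}$. Thus every such $\gamma$ is joined to the same point $y$ in $\{v\ge0\}\cap9Q$. $\square$

From now on, the cells have side $R$, a large fixed integer. A cell $Q$ is *good* if every $v$ with $\|v-f\|_{C^1(10Q)}\le R^{-11}$ has property $U(Q)$, and *bad* otherwise. Exposure now refers to the bad cells.

Apply Lemma 1.3 with $\mathcal B_Q$ empty above the scale $R$, and then Corollary 1.2 with $b=32$. For any given $\epsilon>0$ and for $R$ large,
$$\mathbb P(\text{a given cell lies in a }*\text{-connected set of }V\text{ bad cells})\le\epsilon e^{-cV}.\tag{2.4}$$
We choose $\epsilon$ so small that a given cell is exposed with probability at least $3/4$. By the ergodic theorem, at least half of the cells of a large box of fixed shape are then exposed, with probability tending to one.

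**Proof of Theorem 0.4.** By (2.4), outside an event of probability $e^{-c\ell}$, all bad clusters meeting $B(0,2\ell)$ have diameter at most $\ell/1000$. The loops $\gamma_+$ of adjacent good cells are joined in $\{f\ge0\}$. By (L1), so are the loops of any two exposed cells meeting $B(0,\ell)$, inside $B(0,2\ell)$. Two exposed cells near $\pm(\ell/5)e_1$ give the required long path.

By (L2), any path of diameter $\ell/10$ in $\{f\ge0\}\cap B(0,\ell)$ meets an exposed cell. It is therefore joined to the loop $\gamma_+$ of this cell. The negative sign is treated in the same way. $\square$

## 3. Probability of the presence of a surface of given genus

The upper bound combines (2.4) with Corollary 1.5. For the lower bound, we enclose typical regions in negative shells. We then thread these regions on a tube, so that their genera add up to the prescribed value.

### 3.1 Proof of the upper bound in Theorem 0.2

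We may assume that $g$ is large. Let $\Sigma$ be a compact component of genus at least $g$ which meets a given cell. Let $\Omega$ be the closure of the nodal domain adjacent to $\Sigma$ on its bounded side. Let $A$ be the set of closed cells meeting $\Omega$. It is finite and connected.

Fix a small $\epsilon>0$. If $|A|\le\epsilon g$, then $A$ contains at least $2g$ critical points. By Corollary 1.5, this has probability at most $C\exp(-cg^{2/3})$.

Suppose that $|A|>\epsilon g$, so that $\Omega$ has diameter at least $10R$. Let $Q\in A$ be good. The set $\Omega\cap3Q$ contains a path of diameter at least $R$. By property $U(Q)$, $\Omega$ contains a loop in every neighbouring cell, so all these cells belong to $A$.

Consequently the set given by (L3) consists of bad cells. It is $*$-connected and has $V\ge(\epsilon g)^{2/3}$ elements. It contains a cell within distance $CV$ of the given one. By (2.4), this has probability at most
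$$\sum_{V\ge(\epsilon g)^{2/3}}CV^3e^{-cV}\le C\exp(-cg^{2/3}).\qquad\square$$

### 3.2 The spine and the blocks

Let $g$ be large and $\lambda=\log g$. Write $x=(x_1,x')$ and $\mathcal U=\{|x'|\le3\}$. Fix four surfaces in $\{|x'|<2\}$, each occupying an interval of length $10$ in the variable $x_1$:

* the straight tube $\{|x'|=1\}$;
* this tube with one handle added;
* a left cap and a right cap.

A *spine* is a row made of a left cap, any sequence of straight tubes and handles, and a right cap. Its genus is the number of handles.

Using a partition of unity, we realize each spine as the regular zero set, in the corresponding portion of $\mathcal U$, of a sum $u$ of translates of four fixed functions of $C_c^\infty(\mathbb R^3)$. We may require that:

* $u\le0$ on $\{|x'|\ge2\}$;
* $u\le-1$ on the boundary of this portion of $\mathcal U$;
* $u=1-|x'|^2$ in $\mathcal U$ along the straight parts.

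This zero set is stable under $C^1$-perturbations of some fixed size $\epsilon_1$.

Polynomials times $e^{-|x|^2/2}$ are dense in the Schwartz space. We replace the four functions by such approximations and multiply the sum by $\lambda^2$. This gives $T\in\mathcal H$ with
$$\|T-\lambda^2u\|_{C^1(\mathbb R^3)}\le\epsilon\lambda^2,$$
where $\epsilon$ is fixed and much smaller than $\epsilon_1$. Since scalar products of translates decay rapidly, $\|T\|^2$ is at most $C\lambda^4$ times the length of the spine. Let $T_\rho$ be the analogous sum of straight pieces over $|x_1|\le\rho^{3/2}$, and let $\mathcal K=[-\rho,\rho]^3$.

**Lemma 3.1.** *There exist $c_2,C_2,C,K>0$, with $C_2\ge1$, such that the following holds for $g$ large and every integer $\rho\in[g^{1/10},g^{1/3}]$. There are a function $H_\rho\in\mathcal H$, an integer $y_\rho\in[c_2\rho^3,C_2\rho^3]$ and an event $E_\rho$ depending only on the $f_w$ with $|w|\le K\rho$, with these properties.*

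1. *$\|H_\rho\|\le C\rho$ and $\mathbb P(E_\rho)\ge e^{-C\rho^2}$.*
2. *$H_\rho$ is a combination of functions $\kappa_a$, $a\in\mathbb Z^3\cap2\mathcal K$, with coefficients at most $2\lambda^3$ in absolute value. Moreover $\|H_\rho\|_{C^1(\mathcal U\setminus\mathcal K)}\le\epsilon_1\lambda^2/4$.*
3. *On $E_\rho$, we have $Y_w\le\lambda$ for $|w|\le K\rho$. Moreover, let $v$ be any function within distance $e^{-K\rho^2}$ of $f^{0,K\rho}+T_\rho+H_\rho$ in $C^1(\mathcal K)$. Then $v^{-1}(0)$ meets $\partial\mathcal K$ transversally in exactly two circles, one in each end of $\mathcal U\cap\mathcal K$. These circles form the boundary of a component of $v^{-1}(0)\cap\mathcal K$ of genus $y_\rho$.*

*The constant $K$ may be taken as large as we wish.*

**Proof.** Consider the two boxes
$$\mathcal K_+=[-\tfrac\rho2,\tfrac\rho8]\times[\tfrac\rho4,\tfrac\rho2]\times[-\tfrac\rho8,\tfrac\rho8],\qquad\mathcal K_-=[-\tfrac\rho8,\tfrac\rho2]\times[\tfrac\rho4,\tfrac\rho2]\times[-\tfrac\rho8,\tfrac\rho8].$$
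With probability at least $1/2$, all of the following hold.

* $Y_w\le\lambda$ for $|w|\le\rho^2$, and the origin is $\rho$-calm. In particular $\|f\|_{C^1(2\mathcal K)}\le C\lambda$.
* The bad clusters meeting $\mathcal K$ have diameter at most $\lambda^2/100$.
* Half of the cells of $\mathcal K_+\cap\mathcal K_-$ are exposed.
* $\sum_a\sup_{a+[0,1]^3}|f|^2\le C\rho^2$, where the sum runs over the unit lattice cubes meeting $\partial\mathcal K$. This follows from Markov's inequality.

On this event we define three shifts.

*The shell.* For each unit cube $a+[0,1]^3$ meeting $\mathcal S=\partial\mathcal K\cap\{|x'|\ge2\}$, let $M_a$ be the least integer larger than
$$10\Big(1+\sup_{\mathcal S\cap(a+[0,1]^3)}(f+T_\rho)_+\Big).$$
The first shift is $-\sum M_a\kappa_a$. It makes the field at most $-1$ on $\mathcal S$. On $\mathcal S$, the positive part of $T_\rho$ is at most $\epsilon\lambda^2$ and decays rapidly away from the axis. Hence $\sum M_a^2\le C\rho^2$ and $\max M_a\le20\epsilon\lambda^2$.

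*The two spurs.* Let $S_+$ be the $\lambda^2$-neighbourhood of the segment from $(-3\rho/8,0,0)$ to $(-3\rho/8,3\rho/8,0)$. Let $S_-$ be that of the segment from $(3\rho/8,3\rho/8,0)$ to $(3\rho/8,\rho,0)$. The other two shifts are $\pm\lambda^3\sum_{a\in S_\pm\cap\mathbb Z^3}\kappa_a$. They give the field the sign $\pm$ on $S_\pm$, and their squared norms are $O(\rho\lambda^{10})$.

Let $H$ be the sum of the three shifts and $v_0=f+T_\rho+H$. Then $H$ satisfies the bounds required of $H_\rho$. In $\mathcal U$, near $\partial\mathcal K$, the function $v_0/\lambda^2$ is $C^1$-close to $1-|x'|^2$. So the nodal set of $v_0$ meets $\partial\mathcal K$ in two circles, as required.

The axis lies in a positive domain $\Omega_+$ of $v_0$ in $\mathcal K$. The rest of $\partial\mathcal K$, outside the two discs bounded by the circles, lies in a negative domain $\Omega_-$. By (T1), both circles belong to the unique component between $\Omega_+$ and $\Omega_-$. Let $y$ be its genus.

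The domain $\Omega_\pm$ contains $S_\pm\cap\mathcal K$, which contains an exposed cell of $\mathcal K_\pm$. Near $\mathcal K_+$, the function $v_0$ is the sum of $f$, a nonnegative function and a term of size $e^{-c\rho^2}$ in $C^1$. The symmetric statement holds near $\mathcal K_-$. By (L1) and the definition of a good cell, each exposed cell of $\mathcal K_+\cap\mathcal K_-$ thus contains a loop of $\Omega_+$ linked with a loop of $\Omega_-$. Loops in different cells are unlinked. Capping the component by the two discs and using (T2), we get $y\ge c_2\rho^3$.

There are at most $e^{C\rho^2}$ possible vectors $(M_a)$. So $H$ equals some deterministic $H_\rho$ on an event of probability at least $e^{-C_3\rho^2}$. From this event we remove two events of much smaller probability.

* The function $v_0=f+T_\rho+H_\rho$ has more than $C_2\rho^3$ critical points in $\mathcal K$. Since $\|T_\rho+H_\rho\|\le C\rho$, Corollary 1.5 and (1.1) make this negligible for $C_2$ large.
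* We have $|v_0|+|\nabla v_0|\le e^{-C_4\rho^2}$ somewhere in $\mathcal K$. By (1.2) with $B=\rho^2$, this is negligible for $C_4$ large.

Now $y\le C_2\rho^3$, so $y$ takes a fixed value $y_\rho$ on an event of probability at least $e^{-C\rho^2}$. On this event, perturbations of $v_0$ of size $o(e^{-C_4\rho^2})$ in $C^1(\mathcal K)$ change its nodal set by an isotopy. For $K$ large, $f-f^{0,K\rho}$ is such a perturbation, by (1.3). So we may take for $E_\rho$ the event described in the third assertion. $\square$

### 3.3 Proofs of the lower bound in Theorem 0.2 and of Corollary 0.3

For each fixed $g\ge0$, the probability of finding a component of genus $g$ in a large ball is positive. This follows from the density statement of §3.2 and from (1.1), as in the barrier method of [NS, GW14]. So we may assume that $g$ is large.

Put $g_0=g$. Define inductively
$$\rho_j=\lfloor(g_j/C_2)^{1/3}\rfloor,\qquad g_{j+1}=g_j-y_{\rho_j},$$
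as long as $\rho_j\ge g^{1/10}$. The $g_j$ are nonnegative and decrease geometrically. Hence $\sum\rho_j\le Cg^{1/3}$, and the last remainder $g'$ is at most $Cg^{3/10}$.

Choose a spine of length $O(g^{1/3})$ with $g'$ handles. Choose points $z_j\in10\mathbb Z e_1$ on its axis such that the balls $B(z_j,2K\rho_j)$ are disjoint and meet only straight pieces. Let $T$ be the function of this spine, and set
$$H=T+\sum_jH_{\rho_j}(\cdot-z_j).$$
Then $\|H\|\le Cg^{1/3}$.

Require the translates by $z_j$ of the events $E_{\rho_j}$. For every $w$ outside the balls $B(z_j,K\rho_j)$, require also that $Y_w$ be at most $\lambda$ plus the distance from $w$ to the spine. These requirements are independent, and the last one has probability at least $1/2$. So they hold together with probability at least $\exp(-Cg^{2/3})$.

On this event, consider the cube of center $z_j$ and side $2\rho_j$. On it, $f+H$ differs from the translate of the function in Lemma 3.1 by at most $g^Ce^{-cK^2\rho_j^2}$ in $C^1$. This is less than $e^{-K\rho_j^2}$ for $K$ large. Along the spine and outside these cubes, $(f+H)/\lambda^2$ is within $\epsilon_1$ of $u$ in $C^1(\mathcal U)$.

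The nodal set of $f+H$ therefore has a compact component obtained from the spine by replacing, for each $j$, a cylinder by a surface of genus $y_{\rho_j}$ with two boundary circles. Its genus is $g'+\sum_jy_{\rho_j}=g$, and it lies in a ball of radius $Cg^{1/3}$. By the inequality in (1.1), $f$ itself has such a component with probability at least
$$\exp\big(-2Cg^{2/3}-\|H\|^2\big).$$
This completes the proof of Theorem 0.2. $\square$

**Proof of Corollary 0.3.** By stationarity, $\nu_g\,\mathrm{Vol}\,B(0,Cg^{1/3})$ is at least the probability in the second part of Theorem 0.2. This gives the lower bound.

Let $N$ be the number of critical points of $f$ in the unit ball. It is square integrable by Corollary 1.5. The point of least first coordinate of a compact component is a critical point. So $\nu_g\le C\,\mathbb E[N\mathbf 1_E]$, where $E$ is the event in the first part of Theorem 0.2. The Cauchy–Schwarz inequality gives the upper bound. $\square$

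## 4. Implementation in real projective space

We compare $P_d$ with $f$ on balls of logarithmic radius, precisely enough to take a union bound over the whole space.

### 4.1 Comparison with the local model

Put $\ell=\lfloor(\log d)^2\rfloor$ and $m=\ell^3$. We work on $S^3$. Around any point, use the chart $x\mapsto(1,x/\sqrt d)$, composed with a rotation. In this chart $P_d$ has the law of
$$\sum_{|\alpha|\le d}\sqrt{\omega_\alpha}\,a_\alpha\frac{x^\alpha}{\sqrt{\alpha!}},\qquad\omega_\alpha=\prod_{j<|\alpha|}\Big(1-\frac jd\Big)\le1 .$$
Truncate this sum and the series of $e^{|x|^2/2}f$ at degree $m$.

The density of the first truncation with respect to the second is at most
$$\prod_{|\alpha|\le m}\omega_\alpha^{-1/2}=1+O(m^5/d).\tag{4.1}$$
In particular the two laws are at distance $O(m^5/d)$ in total variation.

As in the proof of Proposition 1.4, both remainders are at most $e^{-m}$ in $C^1(B(0,3\ell))$, outside an event of probability $e^{-m}$. By (1.2), we have $|f|+|\nabla f|\ge e^{-\ell}$ on this ball outside an event of probability $d^{-10}$. By (4.1), the analogous bound holds for $P_d$.

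Outside events of probability $O(d^{-10})$, truncation therefore changes both nodal sets by isotopies of size $o(1)$. So the statements of Theorems 0.2 and 0.4 pass from $f$ to $P_d$ in this ball, with slightly modified radii and diameters. Upper bounds $p$ on probabilities become $2p+O(d^{-10})$, and lower bounds lose $O(m^5/d)$.

### 4.2 Proof of Theorem 0.1

Take charts centered at the $O(d^{3/2})$ points of a net of $S^3$ of mesh $d^{-1/2}$. With probability tending to one, two things hold in all of them. The conclusion of Theorem 0.4 holds. No component contained in $B(0,2\ell)$ and meeting $B(0,2)$ has genus larger than $C(\log d)^{3/2}$, by Theorem 0.2 with $C$ large.

Passing from each chart to the neighbouring ones, we see that all paths of diameter at least $\ell/(2\sqrt d)$ in $\{P_d\ge0\}$ lie in a single component $\Omega_+$. This component meets every chart. The same holds for $\{P_d\le0\}$, with a component $\Omega_-$.

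A nodal component of diameter at least $\ell/(2\sqrt d)$ lies in both $\Omega_+$ and $\Omega_-$. By (T1), there is at most one. There is at least one, since some nodal component separates the interiors of $\Omega_+$ and $\Omega_-$, and it cannot lie in a small ball. Call it $\Sigma$. It is invariant under the antipodal map, so it double covers the unique large component of $Z_d$.

All other components lie in small balls. They are therefore orientable, and their genus is at most $C(\log d)^{3/2}$. This proves the second assertion.

With probability tending to one, the ball $B(0,\ell/2)$ contains $c\ell^3$ exposed cells for $f$. They carry linked pairs of loops which belong to the large domains. Transfer this to $cd^{3/2}\ell^{-3}$ disjoint charts and apply Markov's inequality to the number of charts where it fails. With probability tending to one, we obtain $cd^{3/2}$ linked pairs in disjoint cells, each with one loop in $\Omega_+$ and one in $\Omega_-$. By (T2), $\Sigma$ has genus at least $cd^{3/2}$. This completes the proof of the first assertion.

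For the third, let $0\le g\le c(\log d)^{3/2}$ with $c$ small. By §3.3 and §4.1, with probability at least $d^{-1/50}$, the truncated polynomial of a given chart has a component of genus $g$ in $B(0,\ell)$ which is stable under perturbations of size $e^{-m}$.

Choose $\lfloor d^{1/10}\rfloor$ charts whose centers are at mutual distance at least $d^{-1/20}$ in $\mathbb RP^3$. The covariance of $P_d$ is $\langle X,Y\rangle^d$. Between the complex unit polydiscs of two different charts, its modulus is at most $\exp(-d^{9/10}/4)$. By Cauchy's estimates, the normalized coefficients of degree at most $m$ in different charts have covariances at most $e^{-\sqrt d}$.

The joint law of the truncations is thus at distance $o(1/d)$ from the product law in total variation. Hence the genus $g$ is missing with probability at most
$$\big(1-d^{-1/50}\big)^{\lfloor d^{1/10}\rfloor}+o(1/d)=o(1/d).$$
A union bound over $g$ concludes the proof. $\square$
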